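\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title[Exact smoothness of Arnold tongues]{The exact smoothness of Arnold tongues at the critical line}
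\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach an exponent $r(\alpha)>3/2$ to each irrational $\alpha$ and show that it measures the smoothness of the Arnold $\alpha$-tongue at the critical line. For bounded type, the tongue is $C^r$ for all $r<r(\alpha)$ in every analytic family, and this is optimal except possibly for some quadratic irrationals. In the standard family the exponent is optimal for almost every $\alpha$, and the tongue of the Diophantine number $e-2$ is infinitely smooth.
\end{abstract}

\maketitle

\section{Introduction}

Arnold tongues are the level sets of the rotation number in the standard family
\begin{equation}\label{eq-standard}
f_{\eps,t}(z)=z+t-\frac{1-\eps}{2\pi}\sin2\pi z,\qquad 0\le\eps\le1 .
\end{equation}
These maps induce circle diffeomorphisms for $\eps>0$. On the \emph{critical line} $\eps=0$ they induce critical circle maps, that is, analytic homeomorphisms whose only critical point is a cubic one at $0$. An irrational tongue is a graph $t=\tau_\alpha(\eps)$. We ask how smooth it is at its \emph{tip} $\eps=0$.

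Away from the tip, $\tau_\alpha$ is always $C^1$ (Douady and Yoccoz \cite{DY}, and Slammert, see \cite[\S3]{GY}). It is analytic there if $\alpha$ is Diophantine or, more generally, a Herman number \cite{Ar,He1,Yo1,Ri,FG}. De la Llave and Luque \cite{LL} studied the tip numerically and explained their findings by a ratio of two renormalization exponents. Their conjecture, as recorded in \cite{GY}, is that Diophantine tongues are only finitely smooth at the tip.

Goncharuk and Yampolsky \cite{GY} proved that all irrational tongues are $C^1$ up to the tip, and extended this to multicritical maps in \cite{GY2}. In \cite{GY} they also constructed a renormalization operator with two unstable directions. Let $\lambda_1$ be its minimal expansion rate along the unstable direction tangent to critical maps, and $\lambda_2$ its maximal rate along the other one. Their main theorem says that if $\alpha$ is of bounded type and $\lambda_1>\lambda_2$, then the tongue is $C^k$ with $k=\lfloor\log\lambda_1/\log\lambda_2\rfloor$. This leaves aside unbounded type and the case $\lambda_1\le\lambda_2$. It also gives no upper bound: whether the tongues are analytic at the tip is posed in \cite{GY} as an open question.

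We now state our results. Write $\alpha=[a_1,a_2,\dots]$ and $p_n/q_n=[a_1,\dots,a_n]$, and let $G$ be the Gauss map. We work with lifts to $\bbR$.

\begin{definition}
Let $f$ be a critical circle map with $\rot f=\alpha$, and let $I_n$ be the interval with endpoints $0$ and $f^{q_n}(0)-p_n$. Set
$$
\ell_n=|I_n|,\qquad S_n=\sum_{j=1}^{q_{n+1}}\frac1{|f^j(I_n)|},\qquad r(\alpha)=\liminf_{n\to\infty}\frac{\log S_n}{\log \ell_n^{-2}}.
$$
\end{definition}

By $C^1$-rigidity \cite{KT}, $r(\alpha)$ does not depend on $f$. We consider the same families as \cite{GY}. An analytic family $f_\mu$ of analytic circle maps, with $\mu=(\eps,t,s)$ near $0\in\bbR\times\bbR\times\bbR^l$, is \emph{admissible} if $f_\mu$ is a critical circle map for $\eps=0$ and a diffeomorphism for $\eps>0$, and if $\partial_\eps f'_\mu(0)>0$ and $\partial_tf_\mu>0$. Its irrational tongues are graphs $t=\tau_\alpha(\eps,s)$.

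For non-integer $r$, $C^r$ denotes the H\"older class. We say that $\tau(\eps)$ has an \emph{expansion of order $r$} if $\tau(\eps)=P(\eps)+O(\eps^r)$ as $\eps\to0^+$ for some polynomial $P$. Every $C^r$ function has one.

\begin{theorem}\label{th-bounded}
Let $f_\mu$ be an admissible family with $\rot f_0=\alpha$ of bounded type.
\begin{enumerate}
\item[(a)] For every $r<r(\alpha)$, the function $\tau_\alpha$ is $C^r$ on a neighborhood of $0$ in $\{\eps\ge0\}$.
\item[(b)] If $\alpha$ is not a quadratic irrational, then $\tau_\alpha(\cdot,0)$ has no expansion of any order $r>r(\alpha)$. More precisely, for each $B$ there is a finite set $\mathcal E_B$ of quadratic irrationals, independent of the family, such that this holds whenever $\sup a_n\le B$ and the $G$-orbit of $\alpha$ avoids $\mathcal E_B$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th-standard}
In the standard family \eqref{eq-standard}:
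\begin{enumerate}
\item[(a)] For every irrational $\alpha$, the function $\tau_\alpha$ has expansions of all orders $r<r(\alpha)$.
\item[(b)] If $a_n$ grows at most polynomially, then $\tau_\alpha\in C^r[0,1]$ for all $r<r(\alpha)$.
\item[(c)] For almost every $\alpha$, the function $\tau_\alpha$ has no expansion of any order $r>r(\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop-exponent}
There are universal constants $c,C>0$ such that
$$\max\left(\tfrac32+c,\ cL\right)\le r(\alpha)\le CL,\qquad\text{where } L=\liminf_{n\to\infty}\frac{\log q_n}n .$$
\end{proposition}

For almost every $\alpha$, the digits grow at most polynomially and $L<\infty$. The number $e-2=[1,2,1,1,4,1,1,6,\dots]$ is Diophantine, its digits grow linearly, and $L=\infty$. So the finite smoothness conjecture is true almost everywhere but false as stated:

\begin{corollary}
In the standard family, $\tau_{e-2}\in C^\infty[0,1]$. For almost every $\alpha$, and for every non-quadratic $\alpha$ of bounded type, $\tau_\alpha$ is not $C^\infty$ at the tip, and in particular is not analytic there.
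\end{corollary}

\begin{remark}
Lemma \ref{lem-scales} shows that $r(\alpha)\ge\log\lambda_1/\log\lambda_2$, with equality for quadratic $\alpha$. So Theorem \ref{th-bounded}(a) gives every order of smoothness below the ratio in \cite{GY}, without the hypothesis $\lambda_1>\lambda_2$.
\end{remark}

\begin{remark}
We do not prove that $\mathcal E_B$ is empty. In particular, the optimality of the exponent for the golden mean, numerically about $2.05$ \cite{LL,GY}, remains open. We make no claim at $r=r(\alpha)$. When the digits grow faster than polynomially, we obtain only the expansion at the tip.
\end{remark}

The paper is organized as follows. In \S\ref{sec-real} we prove Proposition \ref{prop-exponent} and estimate distances on the critical line. In \S\ref{sec-kam} we collect facts about tongues of diffeomorphisms. In \S\ref{sec-normal} we put the operator of \cite{GY} into a polynomial normal form and prove Theorem \ref{th-bounded}(a). Part (b) is proved in \S\ref{sec-sharp}, where we show that only finitely many renormalization orbits can carry a polynomial tongue. The proof of Theorem \ref{th-standard} does not use hyperbolicity of renormalization. It rests on a quasiconformal surgery (\S\ref{sec-surgery}) and on estimates for nearly critical diffeomorphisms (\S\ref{sec-near}).

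\section{Real \emph{a priori} bounds and the exponent}\label{sec-real}

Throughout, $c,C>0$ and $\lambda\in(0,1)$ are constants that may change from line to line, and $A\asymp B$ means $c\le A/B\le C$. The partition $\cP_n$ consists of the intervals $f^j(I_n)$, $0\le j<q_{n+1}$, and $f^j(I_{n+1})$, $0\le j<q_n$. We use the bounds of Herman, \'Swi\k{a}tek and Yoccoz in the following form.

\begin{theorem}[see {\cite[\S\S3--4]{dFdM}}]\label{th-real}
There is a universal $K$ such that for a critical circle map with irrational rotation number and all large $n$:
\begin{enumerate}
\item[(a)] adjacent atoms of $\cP_n$ have lengths within a factor $K$ of each other;
\item[(b)] the distortion of $f^{j-i}$ on $f^i(I_n)$ is at most $K$ for $0<i\le j\le q_{n+1}$;
\item[(c)] each atom of $\cP_{n+1}$ is at least $K^{-1}a_{n+2}^{-2}$ times as long as the atom of $\cP_n$ containing it.
\end{enumerate}
The threshold for $n$ is uniform on compact families of critical circle maps. In particular, $\ell_{n+1}\asymp\ell_n$ and $\ell_{n+k}\le C\lambda^k\ell_n$.
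\end{theorem}

\begin{lemma}\label{lem-S}
For large $n$,
$$S_n\ge q_{n+1}^2,\qquad S_{n+1}\le Ca_{n+2}^3S_n,\qquad S_{n+k}\ell_{n+k}^3\ge c(1+c)^kS_n\ell_n^3 .$$
\end{lemma}

\begin{proof}
The first inequality is Cauchy--Schwarz, since the intervals in $S_n$ have disjoint interiors. An atom $f^j(I_{n+1})$ of $\cP_{n+1}$ is either adjacent to $f^j(I_n)$, with $j<q_n$, or is one of $a_{n+2}$ such atoms inside some $f^i(I_n)$. So Theorem \ref{th-real}(a),(c) gives the second inequality.

Let $v=f(0)$ and $A_n=\sum_{j<q_{n+1}}1/Df^j(v)$. By Theorem \ref{th-real}(b), $S_n\ell_n^3\asymp A_n$ and $Df^{q_{n+1}}(v)\asymp(\ell_n/\ell_n^3)\ell_{n+1}^2\asymp1$. Also $f^{q_{n+1}}(v)\in f(I_{n-1})$ modulo $1$. Hence $Df^{q_{n+1}+j}(v)\le C\,Df^j(v)$ for $j<q_n$. Since $q_{n+2}\ge q_{n+1}+q_n$, we get $A_{n+1}\ge A_n+cA_{n-1}$ with a universal $c$. This proves the third inequality.
\end{proof}

Proposition \ref{prop-exponent} follows, because $\log\ell_n^{-1}\asymp n$ and $a_1\cdots a_n\le q_n$.

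The next estimates are in the spirit of \cite{Sw1}.

\begin{lemma}\label{lem-overtake}
Let $f$ be a lift of a $C^1$ circle homeomorphism, $J=[u,v]$, and $S=\sum_{j=1}^q|f^jJ|^{-1}$. Suppose that $K^{-1}\le Df^{q-j}\cdot|f^jJ|/|f^qJ|\le K$ on $f^jJ$ for $1\le j\le q$. Let $g$ be increasing.
\begin{enumerate}
\item[(a)] If $h>K/S$, and $g\ge f+h$ at $u,v$ and on $fJ,\dots,f^{q-1}J$, then $g^q(u)\ge f^q(v)$.
\item[(b)] If $0\le h<1/(KS)$ and $g\le f+h$, then $g^q(u)\le f^q(u)+KhS|f^qJ|$.
\end{enumerate}
The same holds with the orientation reversed.
\end{lemma}

\begin{proof}
With $y_j=g^j(u)$,
$$g^q(u)-f^q(u)=\sum_{j=1}^q\left[f^{q-j}(g(y_{j-1}))-f^{q-j}(f(y_{j-1}))\right].$$
In (a), once $y_j\ge f^j(v)$, this inequality persists. If it never occurred, then $y_j\in f^jJ$ for all $j$, and the sum would exceed $|f^qJ|$, which is absurd. In (b) we may take $g=f+h$. By induction on $j$, the partial sums stay below $KhS|f^qJ|<|f^qJ|$ and $y_j\in f^jJ$.
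\end{proof}

Write $t_\beta=\tau_\beta(0,0)$.

\begin{corollary}\label{cor-line}
Let $f=f_{0,t_\alpha,0}$ belong to an admissible family, let $n$ be large, and let $\beta$ be irrational.
\begin{enumerate}
\item[(a)] If a lift $g$ of a circle homeomorphism satisfies $g\ge f+C/S_n$ at $0$ and outside the interior of $I_n\cup I_{n+1}$ modulo $1$, then $\rot g\ge p_{n+1}/q_{n+1}$.
\item[(b)] If $\beta$ lies between $\alpha$ and $p_{n+1}/q_{n+1}$, then $|t_\beta-t_\alpha|\le C/S_n$.
\item[(c)] If $p_{n+1}/q_{n+1}$ lies between $\alpha$ and $\beta$, then $|t_\beta-t_\alpha|\ge c/S_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem-overtake} to $J=I_n$ and $q=q_{n+1}$. Since $f^q(v)\ge u+p_{n+1}$, we get (a), and (b) follows from (a) and its mirror image. If $|t-t_\alpha|<c/S_n$, then $f^q_{0,t,0}(0)-p_{n+1}$ has the same sign as for $t=t_\alpha$, because $\ell_{n+1}\asymp|f^qI_n|$. This gives (c).
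\end{proof}

\section{Tongues away from critical circle maps}\label{sec-kam}

An analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation \cite{He1,Yo1}. We also need the local theorem with parameters.

\begin{theorem}[\cite{Ar}; see also \cite{He1,Ri}]\label{th-arnold}
Fix a strip around $\bbR$. There are $c,C$ with the following property. Let $0<\gamma<1/2$ and $|q\beta-p|\ge\gamma q^{-2}$ for all $p/q$. Let $\mathcal B_\gamma$ be the ball of radius $c\gamma^C$ in the space of bounded holomorphic $1$-periodic functions on the strip. There is a real-symmetric holomorphic function $\xi$ on $\mathcal B_\gamma$, with $|\xi(\phi)|\le2\|\phi\|$ and $d\xi(0)\phi=\int_0^1\phi$, such that $z+\beta+\phi(z)-\xi(\phi)$ is conjugate to $z+\beta$. The conjugacy is real for real $\phi$, and is $O(\gamma^{-C}\|\phi\|)$-close to the identity on the strip of half the width.
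\end{theorem}

If $\phi$ is real and $z+\beta+\phi$ has rotation number $\beta$, then $\xi(\phi)=0$ by monotonicity.

\begin{lemma}\label{lem-local}
Let $g_{w,y}=z+\beta+\phi_{w,y}$, where $\phi_{w,y}\in\mathcal B_\gamma$ is holomorphic and real-symmetric in $(w,y)$ in the unit polydisk, $y$ is one-dimensional, and $\phi_{0,0}=0$. Suppose that $b=\int_0^1\partial_y\phi_{0,0}\ge\theta$, where $0<\theta\le\gamma$.
\begin{enumerate}
\item[(a)] There is a holomorphic function $y(w)$ on $|w|<\theta^C$, with $y(0)=0$ and $|y(w)|<1$, such that $\rot g_{w,y(w)}=\beta$ for real $w$.
\item[(b)] For each $k$ there is $C_k$ such that for real $|y|<\theta^{C_k}$,
$$\rot g_{0,y}=\beta+by+b_2y^2+\dots+b_ky^k+O\big(|y/\theta^{C_k}|^{k+1}\big),\qquad |b_j|\le\theta^{-C_k}.$$
Conversely, $y$ has an expansion of the same kind in powers of $\rot g_{0,y}-\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply the implicit function theorem and Cauchy estimates to $\xi(\phi_{w,y})=0$. For (b), conjugate by $h_y=\id+\sum_{j\le k}y^jw_j$. The $w_j$ are found successively from equations $w_j(z+\beta)-w_j(z)=b_j-v_j(z)$, where $v_j$ is already known and $b_j$ is its mean. Each step loses a power of $\gamma$ and a fixed part of the strip. The result differs from the translation by $\beta+by+\dots+b_ky^k$ by the stated error, and so does its rotation number. The last assertion follows by inverting the polynomial.
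\end{proof}

Thus the rotation number has a formal Taylor series at each Diophantine parameter. The next lemma says that mode locking forces this series to diverge.

\begin{lemma}\label{lem-diverge}
Let $g_y$ be an analytic family of analytic circle diffeomorphisms with $\partial_yg_y>0$ and $\rot g_0$ Diophantine. If the Taylor series of $\rot g_y$ at $0$ converges, then $\rot g_y$ is strictly increasing near $0$.
\end{lemma}

\begin{proof}
For small $y$ with $\Im y>0$, the curve $g_y(\bbR/\bbZ)$ lies above $\bbR/\bbZ$. Gluing the two curves by $g_y$ gives a torus $\bbC/(\bbZ+\varrho(y)\bbZ)$ with $\Im\varrho>0$. This is Arnold's complex rotation number, and it is holomorphic in $y$ (\cite[Ch.~2, Prop.~2]{Ri}; see also \cite{BG}).

We claim that if $y_1$ is real and $\rot g_{y_1}$ is Diophantine, then the Taylor series of $\rot g_y$ at $y_1$ is an asymptotic expansion of $\varrho(y_1+iu)$ as $u\to0^+$. The argument refines that of Moldavskis, reproduced in \cite{BG}. Take $y_1=0$, linearize $g_0$, and conjugate by the map $h_y$ from the previous proof. Along the homotopy $\id+\nu(h_y-\id)$, $0\le\nu\le1$, the $y$-derivative at $0$ of the conjugated family is a convex combination of $\partial_yg$ and its mean, so it is positive. Hence the circle stays disjoint from its image, and the torus does not change. Now $g_{iu}$ is $O(u^{k+1})$-close in $C^1$ to the translation by $\zeta=\beta+b\,iu+\dots+b_k(iu)^k$, and $\Im\zeta\asymp u$. Linear interpolation between the boundary curves gives a $(1+O(u^k))$-quasiconformal map between the two tori. So $\varrho(iu)=\zeta+O(u^{k+1})$, as claimed.

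By the local Nevanlinna representation, $\varrho(y)=\int(x-y)^{-1}d\sigma(x)+\psi(y)$. Here $\sigma$ is a finite positive measure on an interval around $0$, and $\psi$ is holomorphic and real-symmetric near $0$. By the claim, $\int(x^2+u^2)^{-1}d\sigma$ has an asymptotic expansion in powers of $u^2$, and this expansion converges. By induction and monotone convergence, its coefficients are $\pm\int x^{-2j}d\sigma$. These moments therefore grow at most geometrically, so $\sigma$ vanishes near $0$. Hence $\varrho$ extends analytically to a neighborhood of $0$, with $\varrho'(0)=b>0$.

The endpoints of an interval of constancy of $\rot g_y$ are limits of Diophantine parameters, at which $\rot g_y=\varrho(y)$. Since $\varrho$ is injective near $0$, there is no such interval near $0$.
\end{proof}

\section{Normal forms for renormalization and proof of Theorem \ref{th-bounded}(a)}\label{sec-normal}

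Fix $B$. Let $\Sigma=\{1,\dots,B\}^\bbZ$ and $\alpha(\omega)=[\omega_1,\omega_2,\dots]$. The cylinder renormalization $\cR_{\rm cyl}f$ of \cite{Ya} is a first return map of $f$, written in a conformal chart $\Psi$ with $\Psi(0)=0$. It acts on rotation numbers as an iterate $G^N$. We take the following from \cite[Theorems 1.1 and 3.4, \S4 and \S6]{GY}.

\begin{theorem}[\cite{GY}]\label{th-GY}
There is a complex Banach manifold $D$ with a real structure and an embedding $\omega\mapsto g_\omega$ of $\Sigma$ into its real slice. Near the image $\Lambda$ there are real-symmetric analytic maps $\cR$, $p$ and $x$, with values in $D$, in the analytic maps of a strip around $\bbR/\bbZ$, and in $\bbC$ respectively. They have the following properties.
\begin{enumerate}
\item[(i)] $\cR$ has compact derivative, and $\cR g_\omega=g_{\sigma\omega}$, where $\sigma$ is the shift by $N$ digits. The set $\Lambda$ is hyperbolic, with two-dimensional unstable bundle.
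\item[(ii)] $p\cR=\cR_{\rm cyl}p$ and $\rot p(g_\omega)=\alpha(\omega)$. For real $g$, the map $p(g)$ is a critical circle map if $x(g)=0$, and a diffeomorphism if $x(g)>0$.
\item[(iii)] $x$ is a submersion, and $x(\cR g)=\Psi'(0)^2x(g)$. The local stable manifolds are hypersurfaces in $D_0=\{x=0\}$. For $f=p(g_\omega)$ there is a unique probability measure $\nu$ with $\int(w\circ f-f'w)\,d\nu=0$ for all continuous $w$. A real vector $v\in T_{g_\omega}D_0$ is stable if and only if $\int dp(v)\,d\nu=0$.
\item[(iv)] Let $f_\mu$ be admissible, and let the digits of $\alpha=\rot f_0$ be at most $B$. There is an analytic family $\hat f_\mu$ in $D$ such that $p(\hat f_\mu)$ is, up to conjugacy by a translation, a renormalization of $f_\mu$ of some fixed order. The function $x(\hat f_\mu)/\eps$ is analytic and positive. The points $\hat f_\mu$ with $\eps=0$ and $\rot f_\mu=\alpha$ lie in the local stable manifold of one point $g_\omega$, and $\partial_t\hat f_\mu$ is transversal to it in $D_0$.
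\end{enumerate}
\end{theorem}

\subsection{Polynomial coordinates}

At each $g_\omega$ choose a real-symmetric chart $(x,y,z)$, continuous in $\omega$, in which the local stable manifold is $\{x=y=0\}$ and the local unstable manifold $W_\omega$ is $\{z=0\}$. Replace $\cR$ by a high even iterate. Then $\cR^{-1}\colon W_{\sigma\omega}\to W_\omega$ is a map $\Gamma_\omega$ of a fixed bidisk to itself, with $\Gamma_\omega(0)=0$ and $\|d\Gamma_\omega\|<1/2$. The matrix $d\Gamma_\omega(0)$ is triangular. Let $u_\omega>0$ and $v_\omega$ be its diagonal entries, corresponding to $x$ and $y$. Fix $d$ with $u_\omega^d\le|v_\omega|/4$ for all $\omega$. In \S\S\ref{sec-normal}--\ref{sec-sharp}, \emph{polynomial in $X$} means polynomial of degree less than $d$.

Given $f_\mu$, take $\omega$ from (iv) and put $\omega^n=\sigma^n\omega$. For small complex $s$, the surface $(\eps,t)\mapsto\hat f_{\eps,t,s}$ crosses the stable manifold of $g_\omega$ transversally. By the inclination lemma, for $n\ge n_0$ its image under $\cR^n$ contains a graph $M_n$ over the bidisk, exponentially close to $W_{\omega^n}$. The map $\Gamma_n=\cR^{-1}\colon M_{n+1}\to M_n$ is exponentially close to $\Gamma_{\omega^n}$. Everything is holomorphic in $s$, with uniform bounds.

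Regard $\eps$ and $t$ as functions on $M_n$, and put $U_n=\partial_x\eps(0)$, $V_n=\partial_yt(0)$. The diagonal entries of $d\Gamma_n(0)$ are $u_n=U_{n+1}/U_n$ and $v_n=V_{n+1}/V_n$. The next lemma is a non-stationary Poincar\'e--Dulac normal form; compare \cite{GK}.

\begin{lemma}\label{lem-normal}
There are real-symmetric charts $(X,Y)$ of fixed size on all $W_\omega$ and $M_n$ with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma_\omega(X,Y)=(u_\omega X,\,v_\omega Y+Q_\omega(X))$, and likewise for $\Gamma_n$. The $Q$'s are polynomials in $X$ with bounded coefficients, and $Q(0)=0$.
\item[(b)] On $M_n$ we have $\eps=U_nX$ and $t=P_n(\eps)+V_nY$, where $\deg P_n<d$ and $P_{n+1}(\eps)=P_n(\eps)+V_nQ_n(\eps/U_{n+1})$.
\item[(c)] The charts are continuous in $\omega$ and holomorphic in $s$. The distance between the charts on $M_n$ and $W_{\omega^n}$ tends to zero.
\item[(d)] If $\omega'$ is close to $\omega$ and $\omega'_i=\omega_i$ for all $i\le0$, then the transition between their charts is $(X,Y)\mapsto(cX,\,c'Y+Q(X))$, where $Q$ is a polynomial in $X$.
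\end{enumerate}
\end{lemma}

\begin{proof}
On $M_n$ put $X=\eps/U_n$ and $\Omega=d\eps\wedge dt/(U_nV_n)$. Write the first component of $\Gamma_j$ as $x\tilde u_j(x,y)$. Apart from one factor that comes from $M_{n_0}$ and tends to $1$,
$$\frac Xx=\prod_{n_0\le j<n}\frac{\tilde u_j}{u_j}\circ\Gamma_{j+1}\circ\dots\circ\Gamma_{n-1},$$
and the $j$-th factor is $1+O(2^{j-n})$. The density of $\Omega$ with respect to $dx\wedge dy$ is a similar product of Jacobians. On $W_\omega$, define $X$ and $\Omega$ by the corresponding infinite products along the backward orbit.

In both cases $(X,y)$ is a chart of fixed size. Define $Y^0$ by $dX\wedge dY^0=\Omega$ and $Y^0|_{y=0}=0$. Each $\Gamma$ multiplies $X$ by $u$ and $\Omega$ by $uv$. So it has the form $(uX,\,vY^0+Q^0(X))$, with $Q^0$ bounded, holomorphic and zero at $0$. Likewise, $t=\gamma_n(\eps)+V_nY^0$ on $M_n$ for some holomorphic $\gamma_n$.

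Let $Q$ be the Taylor polynomial of $Q^0$ of degree less than $d$. We look for $Y=Y^0+R(X)$ with $R=O(X^d)$. Condition (a) reads
$$R_{n+1}(X)=v_n^{-1}\big(R_n(u_nX)+Q_n^0(X)-Q_n(X)\big).$$
By the Schwarz lemma and the choice of $d$, the right side contracts $R_n$ by a factor of at least $2$. So there is a unique bounded solution along each two-sided orbit. On the surfaces $M_n$ we start from $R_{n_0}(X)=(\gamma_{n_0}-P_{n_0})(U_{n_0}X)/V_{n_0}$, where $P_{n_0}$ is the Taylor polynomial of $\gamma_{n_0}$. The resulting solution is asymptotic to the two-sided one. This proves (a)--(c).

For (d), let $\Theta_n$ be the transition between the charts of $\sigma^{-n}\omega$ and $\sigma^{-n}\omega'$. Then $\Theta_n\to\id$ and $\Theta_0=(A'_n)^{-1}\Theta_nA_n$, where $A_n,A_n'$ are compositions of $n$ maps as in (a). The ratio $X'/X$ and the Jacobian of $\Theta_0$ are constant multiples of the same functions for $\Theta_n$, composed with $A_n$. Letting $n\to\infty$, we see that both are constant. So every $\Theta_n$ has the form $(cX,\,c'Y+\tilde Q_n(X))$. The $d$-th derivative of $\tilde Q_0$ is that of $\tilde Q_n$ times a factor $O(2^{-n})$, so it vanishes.
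\end{proof}

\subsection{Tongues in the unstable manifolds}

Let $f^\omega_{X,Y}$ be the family of maps $p(W_\omega)$. By Theorem \ref{th-GY}(iii), we may choose the sign of $Y$ so that $\int\partial_Yf^\omega_{0,0}\,d\nu>0$. By the Hahn--Banach theorem and the uniqueness of $\nu$, there is then a trigonometric polynomial $w$ with $\partial_Yf+w\circ f-f'w>0$ at $X=Y=0$. Conjugating by $z+Yw(z)$, we may assume that
\begin{equation}\label{eq-monotone}
\partial_Yf^\omega_{X,Y}>0\qquad\text{for }0\le X\le\delta,\ |Y|\le\delta .
\end{equation}
By compactness, $\delta$ is uniform and finitely many $w$ suffice.

The rotation numbers of $f^\omega_{0,\pm\delta}$ lie on opposite sides of $\alpha(\omega)$. Hence there is $\delta'\ll\delta$ such that for $0\le X\le\delta'$, every irrational $\beta$ close to $\alpha(\omega)$ is attained at exactly one point $Y=T_\omega(X,\beta)\in(-\delta,\delta)$. Rescale $X$ so that $\delta'=1$. The function $T$ is continuous in all its variables, and
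\begin{equation}\label{eq-functional}
T_\omega(u_\omega X,h_\omega(\beta))=v_\omega T_{\sigma\omega}(X,\beta)+Q_\omega(X),
\end{equation}
where $h_\omega$ is the inverse branch of $G^N$ that takes $\alpha(\sigma\omega)$ to $\alpha(\omega)$. In the same way, for large $n$ the $\alpha$-tongue of $f_\mu$ appears in $M_n$ as a graph $Y=T_n(X,s)$, and $T_n-T_{\omega^n}(\cdot,\alpha(\omega^n))\to0$ uniformly.

Let $X$ range over a compact subset of $(0,1]$. The maps on the tongues $\beta=\alpha(\omega)$ form a compact family of diffeomorphisms of type bounded by $B$. Each of them is linearizable. By Theorem \ref{th-arnold}, the linearizations are uniform, also for the nearby maps coming from $M_n$. So Lemma \ref{lem-local} applies with uniform constants, and has two consequences. First, $T_n$ is holomorphic and bounded on a complex neighborhood of fixed size of each real point $(X,s)$. Second, for every $k$,
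\begin{equation}\label{eq-taylor}
T_\omega(X,\beta)=\sum_{j=0}^kT_{\omega,j}(X)(\beta-\alpha(\omega))^j+O(|\beta-\alpha(\omega)|^{k+1})
\end{equation}
uniformly, with $T_{\omega,1}\ne0$. By uniformity, the coefficients are continuous in $(\omega,X)$.

\begin{lemma}\label{lem-scales}
We have $|U_n|\asymp\ell_{nN}^2$ and $|V_n|\asymp1/S_{nN}$, uniformly in $s$. Hence
$$r(\alpha)=\liminf_{n\to\infty}\frac{\log|V_n|}{\log|U_n|}<d .$$
\end{lemma}

\begin{proof}
Since $u_n,v_n$ are exponentially close to $u_{\omega^n},v_{\omega^n}$, we may take $s=0$. By Theorem \ref{th-GY}(iii), $U_n^{-1}\asymp\Psi_n'(0)^2$, where $\Psi_n$ is the composition of the successive charts. The map $\Psi_n^{-1}$ is univalent on a fixed disk around $0$. A closest return of $p(\cR^n\hat f_0)$ of fixed high order lies at a definite distance from $0$, and $\Psi_n^{-1}$ takes it to a closest return of $f_0$ of order $nN+O(1)$. Koebe's theorem gives the first estimate.

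Take an irrational number at a small fixed distance from $\alpha(\omega^n)$. Its tongue in $M_n$ meets $X=0$ at $|Y|\asymp1$. It corresponds to a tongue of $f_\mu$ with $|\beta-\alpha|\asymp q_{nN}^{-2}$. So $|V_n|\asymp|t_\beta-t_\alpha|\asymp1/S_{nN}$ by Corollary \ref{cor-line}(b),(c) and Lemma \ref{lem-S}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-bounded}(a)]
Let $r<r(\alpha)$ be non-integer, so that $|V_j|\le C|U_j|^r$. Given a small $\eps>0$, choose $n$ with $c\le\eps/U_n\le1/2$. Then
$$\tau_\alpha(\eps,s)=P_{n_0}(\eps)+\sum_{n_0\le j<n}V_jQ_j(\eps/U_{j+1})+V_nT_n(\eps/U_n,s).$$
By Cauchy estimates, a derivative of order $k$ in $(\eps,s)$ is $O\big(1+\sum_{j\le n}|U_j|^{r-k}\big)$. This is bounded for $k<r$, and is $O(\eps^{r-k})$ for $k=\lfloor r\rfloor+1$. Hence $\tau_\alpha$ is $C^r$ up to $\eps=0$.
\end{proof}

\section{Polynomial tongues and proof of Theorem \ref{th-bounded}(b)}\label{sec-sharp}

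Let $Z_k$ be the set of $\omega\in\Sigma$ such that $T_{\sigma^i\omega,j}$ is a polynomial in $X$ on $(0,1]$ for all $i\in\bbZ$ and $j\le k$. These sets are closed, $\sigma$-invariant and decreasing. By \eqref{eq-functional}, it is enough to check the condition on $(0,1/2]$.

\begin{lemma}\label{lem-empty}
$\bigcap_kZ_k=\varnothing$.
\end{lemma}

\begin{proof}
Suppose that $\omega$ lies in every $Z_k$, and write $\alpha=\alpha(\omega)$. The polynomials $T_{\sigma^{-n}\omega,j}$ are bounded on $[1/2,1]$, hence on $[0,1]$, by constants $C_j$ independent of $n$. Let $h_n$ be the inverse branch of $G^{nN}$ that takes $\alpha$ to $\alpha(\sigma^{-n}\omega)$. Then
$$h_n(\beta)-h_n(\alpha)=h_n'(\alpha)\eta_n,\qquad\eta_n=\frac{\beta-\alpha}{1+c_n(\beta-\alpha)},\qquad0\le c_n\le1,$$
and $|h_n'(\alpha)|\le C\lambda^n$. Iterate \eqref{eq-functional}. For $j\ge1$, the coefficient of $\eta_n^j$ in the Taylor series of $T_\omega(X,\cdot)$ is $O(C_j\lambda^{nj}C^n)$. This tends to zero for all $j$ beyond some $j_0$. Pass to a subsequence along which $c_n$ converges. We find that the Taylor series of $T_\omega(X,\cdot)$ is a polynomial in a M\"obius function of $\beta$. So it converges, and so does its inverse series.

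By Lemma \ref{lem-diverge}, for each $X\in(0,1]$ the function $Y\mapsto\rot f^\omega_{X,Y}$ is strictly increasing near $T_\omega(X,\alpha)$. Hence there is a rational $p/q$ close to $\alpha$ that is attained at a single $Y$ for uncountably many $X$. By \eqref{eq-monotone}, $(f^\omega_{X,Y})^q=\id+p$ at such points. Again by \eqref{eq-monotone}, the equation $(f^\omega_{X,Y})^q(0)=p$ defines an analytic graph over $0\le X\le1$. So the identity $f^q=\id+p$ holds along the whole graph. This is impossible at $X=0$, where $f$ has a critical point.
\end{proof}

\begin{proposition}\label{prop-finite}
The set $Z_0$ is finite.
\end{proposition}

\begin{proof}
By compactness, some $Z_k$ is empty. So it suffices to show that if $Z_{k+1}$ is finite, then so is $Z_k$. Suppose that $Z_k$ is infinite. Then it contains distinct $\omega,\omega'$ with $\omega_i=\omega_i'$ for all $i\le0$. Otherwise, by compactness, a bounded part of the past would determine the next $N$ digits, and $Z_k$ would be finite.

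Put $\beta_n=\alpha(\sigma^{-n}\omega')$. The difference $\beta_n-\alpha(\sigma^{-n}\omega)$ is nonzero and tends to zero. By Lemma \ref{lem-normal}(d), $T_{\sigma^{-n}\omega}(\cdot,\beta_n)$ is a polynomial on $(0,1/2]$ for large $n$. Let $\Delta$ be any $d$-th divided difference with nodes in $(0,1/2]$. Applying $\Delta$ to \eqref{eq-taylor} at $\beta_n$, we get
$$\Delta T_{\sigma^{-n}\omega,k+1}=O\big(|\beta_n-\alpha(\sigma^{-n}\omega)|\big)\to0 .$$
So all limit points of the backward orbit of $\omega$ lie in $Z_{k+1}$.

Since $Z_{k+1}$ is finite, it contains a periodic $\bar\omega$ with $\bar\omega_i=\omega_i$ for all sufficiently negative $i$. One of $\omega,\omega'$, say $\omega'$, differs from $\bar\omega$. Let $n\to\infty$ through multiples of the period. Then $\beta_n\to\alpha(\bar\omega)$ and $\beta_n\ne\alpha(\bar\omega)$, and $\Delta T_{\bar\omega}(\cdot,\beta_n)=0$ by Lemma \ref{lem-normal}(d). By \eqref{eq-taylor}, $\Delta T_{\bar\omega,j}=0$ for every $j$. The same holds for the shifts of $\bar\omega$. This contradicts Lemma \ref{lem-empty}.
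\end{proof}

\begin{proof}[Proof of Theorem \ref{th-bounded}(b)]
The set $Z_0$ consists of periodic sequences. Let $\mathcal E_B=\{\alpha(\omega):\omega\in Z_0\}$. Suppose that $\tau_\alpha(\cdot,0)$ has an expansion of order $r$, where we may assume $r(\alpha)<r<d$. Put $\phi_n=\log|V_n|-r\log U_n$. Then $\limsup\phi_n/n>0$ by Lemma \ref{lem-scales}. Also $\phi_{n+1}-\phi_n=\psi(\omega^n)+o(1)$, where $\psi(\omega)=\log|v_\omega|-r\log u_\omega$ is continuous.

By Lemma \ref{lem-normal}(b), $T_n(\cdot,0)$ is within $Ce^{-\phi_n}$ of a polynomial on $[0,1]$. The increments of $\phi_n$ are bounded. So if $\phi_n\to\infty$ along a subsequence, then the limit points of $\omega^n$ along it lie in $Z_0$. Choose a neighborhood of $Z_0$ so small that an orbit segment inside it follows a single periodic orbit. There is $M$ such that, for $n\ge n_0$ with $n_0$ large, $\omega^n$ lies in this neighborhood whenever $\phi_n\ge M$.

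Take a large $n$ with $\phi_n\ge cn$. Let $[n_1,n_2)$ be the maximal interval of indices around $n$, beyond $n_0$, on which $\phi_j\ge M$. Then $\phi_{n_1}=O(1)$ and $n-n_1\ge c'n$. On this interval $\omega^j$ follows one periodic orbit. If $\chi$ is the mean of $\psi$ over that orbit, then
$$\phi_j=\chi\cdot(j-n_1)+o(j-n_1)\qquad\text{as }j-n_1\to\infty,\ j\le n_2 .$$
There are finitely many possible values of $\chi$, so taking $j=n$ shows that $\chi>0$. But then $\phi_j$ cannot return below $M$, and $n_2=\infty$. Thus the $G$-orbit of $\alpha$ meets $\mathcal E_B$.
\end{proof}

\section{Splitting the critical point and proof of Theorem \ref{th-standard}(a)}\label{sec-surgery}

From now on the family is \eqref{eq-standard}. The quantities $\ell_n,S_n$ refer to $f_{0,t_\alpha}$. The index $n$ is large and even, so that $p_n/q_n<\alpha$. Let $t_*$ be the right endpoint of the $p_n/q_n$-tongue on the critical line, and let $f_*=f_{0,t_*}$.

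\begin{lemma}\label{lem-wander}
For a small $c$ independent of $n$, the disk $D=\{|z|<c\ell_n\}$ satisfies $f_*^j(D)\cap(D+\bbZ)=\varnothing$ for all $j\ge1$. Moreover, $f_*^{q_n}(0)-p_n\asymp\ell_n$, and $|f_*^{q_k}(0)-p_k|\le C^{n-k}\ell_n$ for $n/2\le k<n$.
\end{lemma}

\begin{proof}
Let $g=f_{0,t_\beta}$, where $\beta=[a_1,\dots,a_n,a,1,1,\dots]$ and $a>a_{n+1}$. Then $g\to f_*$ as $a\to\infty$. By monotonicity in $t$, $\ell_n(g)\le\ell_n$ and $\ell_{n-1}(g)\ge\ell_{n-1}$. So $\ell_n(g)\asymp\ell_{n+1}(g)\asymp\ell_n$ by Theorem \ref{th-real}, and the last two assertions follow in the limit.

Let $J=I_n(g)\cup I_{n+1}(g)$ and $1\le j<q_{n+1}(\beta)$. The map $g^{j-1}$ has bounded distortion on $g(J)$. So both components of $g^j(J)\setminus\{g^j(0)\}$ have length $\asymp\ell_n^3Dg^{j-1}(g(0))$. Let $D_j$ be the disk centered at $g^j(0)$ whose radius is half the shorter of these lengths. All singular values of the entire function $g$ are real. Hence the real branch of $g^{-(j-1)}$ extends univalently to $D_j$. By Koebe's theorem, its image contains a disk around $g(0)$ of radius $\asymp\ell_n^3$. So $g^j(D)\subset D_j$ if $c$ is small.

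The interior of $g^j(J)$ contains no integer, and $g^j(0)$ is not in the interior of $J$ modulo $1$. So the distance from $D_j$ to $\bbZ$ is at least a fixed multiple of $\ell_n$. Now let $a\to\infty$.
\end{proof}

Let $\psi$ be a smooth radial function, equal to $1$ on $\frac14D$ and to $0$ outside $\frac12D$, with $|\nabla\psi|\le C/\ell_n$. Put $\tilde f_\kappa(z)=f_*(z)+\kappa z\psi(z)$ on $D$, extend this periodically, and put $\tilde f_\kappa=f_*$ elsewhere. Fix $A\ge3$ and set
$$\rho_n=\ell_n^2/n^A .$$

\begin{lemma}\label{lem-surgery}
On $|\eps|<4\rho_n$ there are bounded holomorphic functions $\gamma_n(\eps)$ and $\kappa(\eps)=\eps(1+o(1))$, and quasiconformal maps $\phi_\eps$ that commute with $z+1$ and depend holomorphically on $\eps$, such that
$$f_{\eps,\gamma_n(\eps)}\circ\phi_\eps=\phi_\eps\circ\tilde f_{\kappa(\eps)} .$$
All of these are real-symmetric. We have $|\phi_\eps(0)|\le C\sqrt{\rho_n}$ and
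\begin{equation}\label{eq-motion}
\left|\log\frac{\phi_\eps(z)-\phi_\eps(z')}{z-z'}\right|\le\frac C{n^A}\log\frac2{|z-z'|}\qquad(|\Im z|\le1,\ 0<|z-z'|\le1).
\end{equation}
For $\eps\ge0$, the point $\gamma_n(\eps)$ is the right endpoint of the $p_n/q_n$-tongue.
\end{lemma}

\begin{proof}
On the support of $\nabla\psi$ we have $|f_*'|\asymp\ell_n^2$. So for $|\kappa|<c'\ell_n^2$ the map $\tilde f_\kappa$ is quasiregular, its Beltrami coefficient is $O(|\kappa|/\ell_n^2)$ and holomorphic in $\kappa$, and $\tilde f_\kappa(D)\subset f_*(D)$. By Lemma \ref{lem-wander}, every orbit visits $D+\bbZ$ at most once. Pull this Beltrami coefficient back from $D+\bbZ$ by the iterates of $f_*$, and extend it by zero. The result is $\tilde f_\kappa$-invariant and holomorphic in $\kappa$. Let $\phi$ integrate it, fix $0$, and commute with $z+1$.

The map $g=\phi\tilde f_\kappa\phi^{-1}$ is entire. Its normalization goes as in \cite{FG}. If $c'$ is small, the dilatation of $\phi$ is less than $3/2$, so $|g(z)-z|\le Ce^{3\pi|\Im z|}$. Hence $g(z)-z$ contains only the Fourier modes $0,\pm1$. The three coefficients are determined by the values of $g$ at the $\phi$-images of three points outside $D+\bbZ$. So they are holomorphic in $\kappa$ and close to those of $f_*$. After adding a small constant to $\phi$, we have $g=f_{\eps(\kappa),t(\kappa)}$.

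The logarithm in \eqref{eq-motion} is holomorphic in $\kappa$ and vanishes at $\kappa=0$. By the H\"older continuity of $\phi^{\pm1}$, its real part is $O(\log(2/|z-z'|))$. The Borel--Carath\'eodory inequality gives \eqref{eq-motion} for $|\kappa|\le8\rho_n$.

The two critical points of $\tilde f_\kappa$ near $0$ solve $\sin^2\pi z=-\kappa/2$. The map $\phi$ takes them to those of $g$, which solve $\sin^2\pi z=-\eps/(2-2\eps)$. Apply \eqref{eq-motion} to this pair of points for $|\kappa|=8\rho_n$. It gives $\eps(\kappa)/\kappa=1+O(n^{1-A})$ on that circle, and hence inside it. By Rouch\'e's theorem we can invert $\eps(\kappa)$ over $|\eps|<4\rho_n$. Put $\gamma_n(\eps)=t(\kappa(\eps))$. The location of the critical points and \eqref{eq-motion} also give the bound on $\phi_\eps(0)$.

Periodic orbits of $\tilde f_\kappa$ avoid $D$. So for $\kappa\ge0$ the real zeros of $\tilde f_\kappa^{q_n}-\id-p_n$ do not depend on $\kappa$. This function is nonnegative for $\kappa=0$, and therefore stays nonnegative. This proves the last assertion.
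\end{proof}

\begin{lemma}\label{lem-approx}
For $0\le\eps\le\rho_n$ we have $0<\tau_\alpha(\eps)-\gamma_n(\eps)\le CS_{n-2}^{-1+1/n}$.
\end{lemma}

\begin{proof}
The lower bound is clear. Let $h=C_1S_{n-2}^{-1+1/n}$. By \eqref{eq-motion},
$$\phi_\eps^{-1}\circ f_{\eps,\gamma_n(\eps)+h}\circ\phi_\eps\ge\tilde f_{\kappa(\eps)}+C_2/S_{n-2},$$
where $C_2$ is large if $C_1$ is. At $0$ and outside $D+\bbZ$ we have $\tilde f_\kappa=f_*\ge f_{0,t_\alpha}-C/S_{n-1}$, by Corollary \ref{cor-line}(b). Also $S_{n-1}\ge cS_{n-2}$, and we may assume $D\cap\bbR\subset I_{n-2}\cup I_{n-1}$. By Corollary \ref{cor-line}(a), $\rot f_{\eps,\gamma_n(\eps)+h}\ge p_{n-1}/q_{n-1}>\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-standard}(a)]
Let $r<r(\alpha)$ be non-integer. Choose $\eta>0$ with $r(1+\eta)<r(\alpha)$, and put $\eps_n=\rho_n^{1+\eta}$. Lemma \ref{lem-approx} gives $|\tau_\alpha-\gamma_n|\le\eps_n^r$ on $[0,\eps_n]$ for large $n$. Let $P_n$ be the Taylor polynomial of $\gamma_n$ of a fixed degree greater than $r(1+\eta)/\eta$. By Cauchy estimates, $|\tau_\alpha-P_n|\le C\eps_n^r$ on $[0,\eps_n]$.

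We have $\eps_{n+2}\asymp\eps_n$ and $\eps_{n+k}\le C\lambda^k\eps_n$. So the coefficient of $\eps^j$ in $P_{n+2}-P_n$ is $O(\eps_n^{r-j})$. For $j<r$, the coefficients of $P_n$ therefore converge with error $O(\eps_n^{r-j})$. For $j>r$ they are $O(\eps_n^{r-j})$. The limits of the former give an expansion of order $r$.
\end{proof}

\section{Nearly critical diffeomorphisms and proof of Theorem \ref{th-standard}(b),(c)}\label{sec-near}

Assume that $a_k\le k^{C_0}$ for large $k$, and take $A=C_0+4$ in the definition of $\rho_n$. Constants may depend on $\alpha$. Put $\theta=\exp(-\log^2n)$.

\begin{proposition}\label{prop-kam}
Fix $c_0>0$. Let $n$ be large and even, and let $c_0\rho_n\le\eps_0\le\rho_n$.
\begin{enumerate}
\item[(a)] The function $\tau_\alpha$ extends holomorphically to $|\eps-\eps_0|<\theta^C\rho_n$, and is bounded there by a constant.
\item[(b)] For each $k$ there are a constant $C_k$ and a polynomial $P$ of degree at most $k$ such that, for irrational $\beta$ with $q_n^2|\beta-\alpha|\le\theta^{C_k}$,
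$$|\tau_\beta(\eps_0)-P(\beta)|\le\big(\theta^{-C_k}q_n^2|\beta-\alpha|\big)^{k+1}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f=f_{\eps_0,\tau_\alpha(\eps_0)}$ and $h_0=\tau_\alpha(\eps_0)-\gamma_n(\eps_0)>0$. Write $m_k(x)=|f^{q_k}(x)-x-p_k|$, and let $J_k(x)$ be the interval with endpoints $f^{q_k}(x)-p_k$ and $f^{-q_k}(x)+p_k$. Put $W(x)=(\sin^2\pi x+\eps_0)^{1/2}$ and $\|J\|=\int_Jdx/W$. The circle has $\|\cdot\|$-length $O(n)$. On the complex disk of radius $cW(x)$ around a real point $x$,
$$|f'|\asymp W(x)^2,\qquad|\cN f|\le C/W(x),\qquad|\cS f|\le C/W(x)^2,$$
where $\cN f=f''/f'$ and $\cS f$ is the Schwarzian derivative. We write $f[x,y]$ for the difference quotient, and $|x|$ for the distance from $x$ to $\bbZ$.

\step{Step 1. Real bounds for $f$.}
The distortion under $f$ of the cross-ratio $\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}$, where $x_1<x_2<x_3<x_4$, equals
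$$\frac{f[x_1,x_2]f[x_3,x_4]}{f[x_1,x_3]f[x_2,x_4]} .$$
This is always bounded above, since $f[x,y]\asymp\max_{[x,y]}f'$. It is at most $1$ on the arc $\cos2\pi x<1-\eps_0$, where $\cS f<0$. On the complementary arc, of length $O(\sqrt{\eps_0})$, it is at most $\exp(C|x_4-x_1|/\sqrt{\eps_0})$. So the product of the distortions over any family of disjoint intervals is bounded by an absolute constant.

The Herman--\'Swi\k{a}tek theorem \cite{He2,Sw2,Pe} states that such a bound implies $m_k(f^{q_k}x)\asymp m_k(x)$ for all $x$ and all $k\ge k_0$, with constants depending only on the bound. Covering intervals of one level by adjacent intervals of another, we deduce
\begin{equation}\label{eq-HS}
m_k(y)\asymp m_k(x)\ \ (y\in J_k(x)),\qquad m_{k+j}\le C\lambda^jm_k,\qquad m_{k+1}\ge C^{-a_{k+2}}m_k .
\end{equation}
In particular, $m_k\ge\exp(-n^{A-2})$ for $k_0\le k\le2n$.

Let $x_*=\phi_{\eps_0}(0)$. The orbits of $0$ under $\tilde f_\kappa$ and $f_*$ coincide, and $f>f_{\eps_0,\gamma_n(\eps_0)}$. So Lemma \ref{lem-wander} and \eqref{eq-motion} give $m_n(x_*)\ge c\ell_n$, and $m_k(x_*)\le C^{n-k}\ell_n$ for odd $k\in[n/2,n)$. Thus $m_n(x_*)\asymp\ell_n$.

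For any $x$, the half of $J_k(x)$ that points towards $x_*$ either contains $x_*$ or is shorter than $|x-x_*|$. Hence $m_n(x)\le C\lambda^{n-k}(|x|+C^{n-k}\ell_n)$ for these $k$. Taking $k=n-1$, and then $n-k\asymp\log n$, we get
\begin{equation}\label{eq-small}
m_n\le n^CW\ \text{ everywhere},\qquad m_n(x)\le W(x)/n\ \text{ for }|x|\ge n^C\ell_n .
\end{equation}
Let $\delta$ be a fixed large negative power of $n$, to be chosen in Step 6. Choose an even $N$ with $N-n\asymp\log n$ such that $m_N\le\delta^2W/n$ everywhere.

\step{Step 2. Distortion.}
For $k\ge n$ and $0\le j\le q_{k+1}$ we claim that
\begin{equation}\label{eq-dist}
n^{-C}\le Df^j(x)\,\frac{m_k(x)}{m_k(f^jx)}\le n^C,
\end{equation}
and that for $k=N$ the middle expression is $\asymp1$.

Let $T=J_k(y)=[y_-,y_+]$. The logarithm of $f'(y)f[y_-,y_+]/(f[y_-,y]f[y,y_+])$ is $O(\|T\|)$, by the bound on $\cN f$. For small $\|T\|$ it is $O(\|T\|^2)$, because it is a double integral of $\partial_x\partial_{x'}\log f[x,x']=O(W^{-2})$. By \eqref{eq-HS}, the product of these ratios over $y=x,\dots,f^{j-1}x$ is comparable to the middle expression in \eqref{eq-dist}.

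The intervals $T$ have bounded overlap. Those that meet the arc $|x|\le n^C\ell_n$ have total $\|\cdot\|$-length $O(\log n)$. The others have $\|T\|=O(1/n)$ by \eqref{eq-small}, so $\sum\|T\|^2=O(1)$ over them. For $k=N$ all the intervals have $\|T\|=O(1/n)$. The claim follows.

\step{Step 3. Passing from level $n$ to level $N$.}
Let $n\le k<N$. By the chain rule for $\cN$, \eqref{eq-small} and \eqref{eq-dist},
$$|m_{k+1}''(x)|\le\frac{n^C}{m_k(x)}\sum_{j<q_{k+1}}\frac{m_k(f^jx)}{W(f^jx)}\le\frac{n^C}{m_k(x)} .$$
Suppose that $m_{k+1}(x)=\eta\,m_k(x)$ with $\eta$ small. A positive function $g$ satisfies $g(x+u)\le2g(x)+u^2\max|g''|$, the maximum being over $[x-|u|,x+|u|]$. So $m_{k+1}\le n^C\eta\,m_k(x)$ within distance $\sqrt\eta\,m_k(x)$ of $x$. The orbit of $x$ under $f^{q_{k+1}}-p_{k+1}$ leaves $J_k(x)$ after $a_{k+2}+1$ steps. Hence $\eta\ge n^{-C}$. Multiplying over the levels, we get
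\begin{equation}\label{eq-levels}
m_N\ge\theta^Cm_n,\qquad q_{N+1}\le\theta^{-C}q_n .
\end{equation}

Let $x_0$ be a minimum point of $m_N$. Put $m=m_N(x_0)$, $x_j=f^j(x_0)$, and $S=\sum_{j=1}^{q_{N+1}}1/m_N(x_j)$. For $h<h_0$ we have $(f-h)^{q_n}>\id+p_n$. Apply the mirror image of Lemma \ref{lem-overtake}(a) to $J=[y,f^{q_n}y-p_n]$ and $q=q_n$, using \eqref{eq-dist}. It gives $h_0\sum_{j=1}^{q_n}1/m_n(f^jy)\le n^C$ for every $y$. With \eqref{eq-levels}, this yields
\begin{equation}\label{eq-h0}
h_0S\le\theta^{-C}.
\end{equation}

\step{Step 4. Complex estimates.}
We follow Yoccoz \cite{Yo1,Yo2}. For $j\le q_{N+1}$, the chain rule for $\cS$ and Step 2 give, on the real line,
\begin{equation}\label{eq-schw}
|\cS f^j(x)|\le\frac C{m_N(x)^2}\sum_{i<j}\frac{m_N(f^ix)^2}{W(f^ix)^2}\le\frac{C\delta^2}{m^2}.
\end{equation}
At a maximum of $|\cN f^j|$ we have $\cS f^j=-\frac12(\cN f^j)^2$. So $|\cN f^j|\le C\delta/m$ on $\bbR$. We claim that on the disk $\Delta=\{|z-x_0|<100m\}$,
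\begin{equation}\label{eq-affine}
|Df^j(z)/Df^j(x_0)-1|\le C\delta\qquad(j\le q_{N+1}).
\end{equation}
Suppose that the left side is at most $1/2$ for all smaller indices. Then $|f^i(z)-x_i|\le Cm_N(x_i)\ll W(x_i)$ for $i<j$. So $f^j$ has no critical points in $\Delta$, and the bound $|\cS f^j|\le C\delta^2/m^2$ holds on $\Delta$. Integrating $(\cN f^j)'=\cS f^j+\frac12(\cN f^j)^2$ along radii gives $|\cN f^j|\le C\delta/m$ on $\Delta$. This proves the claim.

Let $F=f^{q_N}-p_N$ and $H=f^{q_{N+1}}-p_{N+1}$, written in the coordinate $\zeta=(z-x_0)/m$. Since $x_0$ is a minimum point, $F'(0)=1$, and so $F=\zeta+1+O(\delta)$. The map $H$ is $O(\delta)$-close to an affine map and commutes with $F$. Hence it is $O(\delta)$-close to a translation.

\step{Step 5. Varying the parameters.}
Let $\theta_1$ be a large fixed power of $\theta$. For complex $|w|,|y|<1$ put
$$\eps=\eps_0+\theta_1\rho_nw,\qquad t=\gamma_n(\eps)+h_0+\theta y/S,\qquad\chi=\phi_\eps\circ\phi_{\eps_0}^{-1}.$$
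Let $\varsigma=\exp(-n^{A-1})$. By Step 1, $\varsigma S$ and $\varsigma/m$ are smaller than any power of $\theta$. At distances at least $\varsigma$, the right side of \eqref{eq-motion} is $O(1/n)$. So Cauchy estimates in $\eps$ give, near the real line,
$$|\chi(z)-\chi(z')-(z-z')|\le\theta_1|z-z'|+C\varsigma\qquad(|z-z'|\le1/2).$$
Also $|\tilde f_{\kappa(\eps)}-\tilde f_{\kappa(\eps_0)}|\le C\theta_1\rho_n\ell_n$, and this difference vanishes outside $D+\bbZ$. Let $D'=\phi_{\eps_0}(D)+\bbZ$. Lemma \ref{lem-surgery} now gives
$$|\chi^{-1}f_{\eps,t}\chi(z)-f(z)|\le e(z):=C\big(\theta/S+\theta_1h_0+\theta_1\rho_n\ell_n\mathbf 1_{D'}(z)+\varsigma\big).$$

Let $z_j$ be an orbit of $\chi^{-1}f_{\eps,t}\chi$ with $|z_0-x_0|<50m$. Pull $z_j$ back to $\Delta$ by $f^{-j}$. As long as the pullbacks stay within $75m$ of $x_0$, they move at step $j$ by at most $Cm\,e(z_j)/m_N(x_{j+1})$, by \eqref{eq-affine} and Step 2.

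We may assume that the constant in the radius of $D$ is so small that $z_j\in D'$ implies $x_j\in J_n(x_*)$ modulo $1$. Then $m_N(x_j)\ge\theta^C\ell_n$ by \eqref{eq-levels}. So there are at most $\theta^{-C}$ such indices $j<q_{N+1}$, and for each of them $m_N(x_{j+1})\ge\eps_0m_N(x_j)\ge\theta^C\rho_n\ell_n$. By \eqref{eq-h0}, the total displacement is at most
$$Cm\big(\theta+\theta_1\theta^{-C}+\varsigma S\big)\le Cm\theta .$$
Now define $F$ and $H$ using $f_{\eps,t}$, in the coordinate $\zeta=(z-\chi(x_0))/m$. They are holomorphic in $(\zeta,w,y)$ for $|\zeta|<40$, and are within $C\theta$ of their values at $w=y=0$. At $w=y=0$ and for real $\zeta$, the chain rule and Step 2 give $\partial_yF>0$ and $\partial_yH\asymp\theta$.

\step{Step 6. Gluing and linearization.}
There is a chart, $O(\delta)$-close to the identity, that conjugates $F$ to $\zeta+1$. To build it, interpolate linearly between the segment $[-5i,5i]$ and its $F$-image, and solve the periodic Beltrami equation, as in \cite[Lemma 4.1]{GY}. The chart is real-symmetric and depends holomorphically on $F$. In it, $H$ becomes a map $g_{w,y}$ of a fixed strip around $\bbR/\bbZ$. This map is $O(\delta)$-close to a rotation and $O(\theta)$-close to $g_{0,0}$. For real parameters with $\rot f_{\eps,t}=\beta$,
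\begin{equation}\label{eq-mobius}
\rot g_{w,y}=\frac{q_{N+1}\beta-p_{N+1}}{q_N\beta-p_N}.
\end{equation}

The number $\beta_0=\rot g_{0,0}=-G^{N+1}(\alpha)$ has $j$-th digit at most $(N+j+1)^{C_0}$. So it satisfies the condition of Theorem \ref{th-arnold} with $\gamma=n^{-C'}$, where $C'$ depends only on $C_0$. Choose $\delta$ to be a large enough power of $\gamma$. Then $g_{0,0}$ is linearized by a map close to the identity. We may therefore assume that $F=\zeta+1$ and $H=\zeta+\beta_0$ at $w=y=0$.

Let $\dot\psi$ be the $y$-derivative of the chart. Then $\partial_yF=\dot\psi(\zeta)-\dot\psi(\zeta+1)$ and $\partial_yg=\partial_yH+\dot\psi(\zeta+\beta_0)-\dot\psi(\zeta)$. Hence
$$\int_0^1\partial_yg=\int_0^1\partial_yH+\int_{\beta_0}^0\partial_yF\ge c\theta .$$
So Lemma \ref{lem-local} applies, with $c\theta$ in place of $\theta$. Its part (a) gives (a). Its part (b) gives (b), by \eqref{eq-mobius} and \eqref{eq-levels}.
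\end{proof}

\begin{proof}[Proof of Theorem \ref{th-standard}(b)]
Since $\alpha$ is Diophantine, $\tau_\alpha$ is analytic on $(0,1]$. Let $r<r'<r(\alpha)$, with $r$ non-integer. By part (a), $g=\tau_\alpha-P$ is $O(\eps^{r'})$ for some polynomial $P$. Every small $\eps_0$ is covered by Proposition \ref{prop-kam}. So $g$ is holomorphic and bounded on a disk around $\eps_0$ of radius $\varrho=\eps_0^{1+o(1)}$.

By the two-constants theorem, $|g|\le C\eps_0^{r'(1-C\eta)}$ on the concentric disk of radius $\eta\varrho$. Fix a small $\eta$. Cauchy estimates give $|g^{(j)}(\eps_0)|\le C\eps_0^{r-j}$ for $j\le\lfloor r\rfloor+1$. Hence $g\in C^r[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-standard}(c)]
Suppose the contrary. Then there are rationals $r'<r$ and a constant $M$ such that the following Borel set $K$ has positive measure. It consists of the $\beta$ with $r(\beta)<r'$ for which $|\tau_\beta-P_\beta|\le M\eps^r$ on $[0,1]$, for some polynomial $P_\beta$ of degree less than $d=\lceil r\rceil$.

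Let $\alpha\in K$ be a density point that is typical for the Gauss map. Its digits grow at most polynomially, $\frac1n\log q_n$ converges, and the block $1,1$ occurs with positive frequency. Fix a small $\eta>0$. There are arbitrarily large even $n$ with $S_n\le C\ell_n^{-2r'}$. For each of them choose $l\in[(1+\eta)n,(1+2\eta)n]$ with $a_{l+1}=a_{l+2}=1$. By Lemma \ref{lem-S}, $S_{l+1}\le e^{C\eta n}S_n$. So $\rho_n^r=o(1/S_{l+1})$ if $\eta$ is small.

Let $J$ be the interval between $p_l/q_l$ and $p_{l+1}/q_{l+1}$. It contains $\alpha$, and $|J|\le q_n^{-2}e^{-c\eta n}$. For $\beta\in K$, polynomial extrapolation gives
$$t_\beta=\sum_{i=1}^d(-1)^{i-1}\binom di\,\tau_\beta(i\rho_n/d)+O(\rho_n^r).$$
Apply Proposition \ref{prop-kam}(b) to each term, with a fixed $k$ that is large compared with $r/\eta$. We obtain a polynomial $P$ of degree at most $k$ such that
\begin{equation}\label{eq-poly}
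t_\beta=P(\beta)+o(1/S_{l+1})\qquad(\beta\in K\cap J).
\end{equation}

Let $\Omega$ be the oscillation of $t_\beta$ over the irrationals in $J$. The mediant $p_{l+2}/q_{l+2}$ lies in the closed middle third of $J$. By Corollary \ref{cor-line}(c), $\Omega\ge c/S_{l+1}$. Let $\beta$ have the same first $l+2$ digits as $\alpha$. Corollary \ref{cor-line}(b) and Lemma \ref{lem-S}, applied at $\beta$, give $\Omega\le C/S_{l+1}(\beta)$. So Corollary \ref{cor-line}(c), applied at $\beta$, gives
\begin{equation}\label{eq-jump}
|t_\beta-t_{\beta'}|\ge c\,\Omega
\end{equation}
for every irrational $\beta'\in J$ on the other side of the mediant.

The relative measure of $K$ in $J$ tends to $1$. By \eqref{eq-poly} and the inequalities of Remez and Markov, $|P'|\le C\Omega/|J|$ on $J$. Choose $\beta,\beta'\in K$ as in \eqref{eq-jump}, both within $o(|J|)$ of the mediant. Then \eqref{eq-poly} gives $|t_\beta-t_{\beta'}|=o(\Omega)$, a contradiction.
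\end{proof}

\end{document}
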